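# Isometric embeddings into non-positively curved spaces that have simple fundamental groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every compact virtually special cube complex embeds isometrically in a compact non-positively curved cube complex whose fundamental group is simple. This follows from a general embedding theorem for spaces with sufficiently many commensurations, which also applies to compact quotients of the buildings of $\mathrm{PGL}_n(\mathbb Q_p)$. For irreducible cube complexes the general theorem has a converse. We also exhibit a CAT(0) group that embeds in no simple group acting geometrically on a geodesically complete CAT(0) space, unless the rank rigidity conjecture is false.

**AMS Classification** 20E32, 20F67; 20E26, 20F65, 22D05

**Keywords** Simple groups, embeddings, non-positive curvature, special cube complexes

## 0 Introduction

Which compact non-positively curved spaces lie inside one whose fundamental group is simple? Bridson [6] proved that every such space lies inside one that has no non-trivial finite-sheeted coverings. He raised the prospect of controlled embeddings into simple groups, and explained why his amalgamation method could not supply them. In this article we construct such embeddings for a large class of spaces and identify obstructions for others.

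We start from a general criterion. Roughly speaking, a space is *flexible* if there are finitely many isometries between its finite coverings that together preserve no non-trivial normal subgroup of its fundamental group. The precise definition is (1.1).

**Theorem A.** *Every flexible space $Y$ admits an isometric embedding into a compact, connected, non-positively curved space $\overline Y$ such that $\pi_1\overline Y$ is simple.*

The definition of flexibility does not involve simple groups, and it can be verified in two quite different settings.

**Theorem B.** (1) *Every compact, connected, virtually special cube complex embeds isometrically, after subdivision, as a subcomplex of a compact non-positively curved cube complex whose fundamental group is simple.*

(2) *For $n\ge3$, the quotient of the Bruhat–Tits building of $\mathrm{PGL}_n(\mathbb Q_p)$ by any torsion-free lattice embeds isometrically in a compact non-positively curved $n$-complex whose fundamental group is simple.*

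By Agol's theorem [1], part (1) applies to every compact non-positively curved cube complex with hyperbolic fundamental group. Thus every right-angled Artin group, every closed hyperbolic 3-manifold group and every finitely presented torsion-free $C'(1/6)$ group is a convex subgroup of a torsion-free simple CAT(0) group. The embedding is quasi-isometric, and the simple group has a finite classifying space and a quadratic Dehn function. Part (2) gives the same conclusions for a family of groups with property (T).

For cube complexes, flexibility is the condition that decides the matter. A CAT(0) cube complex is *essential* if each half-space contains points arbitrarily far from its hyperplane, and *irreducible* if it is not a product.

**Theorem C.** *Let $Y$ be a compact non-positively curved cube complex whose universal cover is unbounded, essential and irreducible. The following are equivalent.*

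(1) *Some cubical subdivision of $Y$ admits a cubical local isometry to a compact non-positively curved cube complex with simple fundamental group.*

(2) *Some cubical subdivision of $Y$ admits a cubical local isometry to a cubically flexible complex.*

*Both conditions imply that $\pi_1Y$ is residually finite.*

There is also an obstruction to abstract embeddings of groups. Leary and Minasyan [16] showed that
$$G_{LM}=\langle a,b,t\mid [a,b]=1,\ ta^2b^{-1}t^{-1}=a^2b,\ tab^2t^{-1}=a^{-1}b^2\rangle$$
is the fundamental group of a compact non-positively curved 3-complex.

**Theorem D.** *Let $\Gamma$ be a simple group acting properly and cocompactly by isometries on a proper, geodesically complete CAT(0) space $X$. If $X$ is a non-trivial product, a symmetric space or a Euclidean building, then $G_{LM}$ does not embed in $\Gamma$.*

The rank rigidity conjecture [4] predicts that on any other unbounded $X$ some element of $\Gamma$ has rank one, and this is incompatible with simplicity [20], [13]. So, granted that conjecture, Bridson's theorem has no unrestricted analogue for simple groups among geodesically complete spaces. We do not remove this dependence on rank rigidity. Nor do we decide whether every cocompactly cubulated group is an abstract subgroup of a simple one.

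The first infinite simple CAT(0) groups were the lattices in products of two trees constructed by Burger and Mozes [9], who also showed how to enlarge a given lattice of that kind to a virtually simple one. Further examples come from the work of Titz Mite and Witzel on exotic 2-dimensional buildings [21], and from that of Amir and Lazarovich on products of a tree with the Davis complex of an Odd graph [2]. Hughes [15] describes lattices in the product of a CAT(0) space and a tree by graphs of groups, a viewpoint that we adopt.

If no geometric control is required, much more is known. Embeddings into finitely presented simple groups are surveyed in [5], and a proof of the Boone–Higman conjecture has recently appeared [18]. Those results do not provide non-positively curved envelopes, and we do not use them.

Like Burger and Mozes, we combine a normal subgroup theorem with a failure of residual finiteness. The new difficulty is that one factor of our product contains copies of a prescribed space, so their local-to-global theory for trees does not apply to it. We deal with this by attaching loops that can be permuted independently at different places.

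Section 1 contains definitions and two lemmas about permutation groups. Theorem A is proved in Section 2 and Theorem B in Section 3. Section 4 is devoted to Theorems C and D.

## 1 Commensurations and correspondences

An element $c$ *commensurates* a subgroup $A$ if $A\cap cAc^{-1}$ has finite index in both $A$ and $cAc^{-1}$. A subgroup of $L$ is *core-free* if it contains no non-trivial normal subgroup of $L$.

**1.1 Definition of Flexibility.** Let $Y$ be a compact, connected, non-positively curved space with universal cover $X$ and deck group $A$. We call $Y$ *flexible* if there are a finitely generated group $L$ of isometries of $X$ containing $A$, and an $L$-orbit $\mathcal V\subset X$ meeting each ball in a finite set, such that

1. $A$ is commensurated by $L$ and is core-free in $L$;
2. $L$ is generated by the stabilizers of the points of $\mathcal V$.

A cube complex is *cubically flexible* if, in addition, $L$ acts by cubical automorphisms and $\mathcal V$ consists of vertices.

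By (1), the subgroups $A\cap cAc^{-1}$ have finite index in $A$ and trivial intersection. So $A$ is residually finite.

**1.2 Correspondences.** Let $Z$ be compact, connected and non-positively curved. A *correspondence* on $Z$ is a covering $p:E\to Z$ of finite degree $d$, possibly disconnected, with a locally isometric involution $\iota$ of $E$ that has no fixed points. We write $\bar e=\iota(e)$. Disjoint unions of correspondences are correspondences.

Fix an even integer $r>\operatorname{diam}Z$. The *mapping torus* $W$ is obtained from $Z\sqcup(E\times[0,r])$ by the identifications
$$(e,0)\sim p(e),\qquad (e,t)\sim(\bar e,r-t).$$
The segment $t_e=\{e\}\times[0,r]$ runs from $p(e)$ to $p(\bar e)$.

Locally $W$ is the product of $Z$ and a tree. It is therefore non-positively curved, and its universal cover is $\widetilde Z\times T$, where $T$ is the $d$-regular tree. By the choice of $r$, the inclusion $Z\to W$ is isometric.

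The group $\pi_1W$ preserves the two factors and is transitive on the vertices of $T$. The subgroup $\pi_1Z$ is a vertex stabilizer, and it permutes the edges at that vertex by the monodromy of $p$. Finally, $\pi_1W$ is generated by $\pi_1Z$ and by loops that cross a single segment $t_e$. Such a loop acts on $\widetilde Z$ by a lift of $\iota$.

Suppose that $\widehat Z\to Z$ is a regular covering with deck group $A$, and that $c$ is an isometry of $\widehat Z$ commensurating $A$. Put
$$Z_c^+=(A\cap c^{-1}Ac)\backslash\widehat Z,\qquad Z_c^-=(cAc^{-1}\cap A)\backslash\widehat Z .$$
Then $c$ and $c^{-1}$ induce an involution of $Z_c^+\sqcup Z_c^-$. We call this the *correspondence of $c$*.

**1.3 A Burger–Mozes Lattice.** There is a square complex with one vertex, covered by a product of two trees, whose fundamental group $\Lambda$ preserves the factors and has a simple normal subgroup $\Lambda_0$ of finite index [9]; see [19] for an explicit example. We fix one.

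The horizontal edges form a rose with free fundamental group $F$ of rank at least 2 and universal cover $T_F$. The square complex is the mapping torus of a correspondence $E_\Lambda$ on this rose. We identify the vertex set of $T_F$ with $F$, so that $\Lambda$ acts on the set $F$.

As $\Lambda$ is torsion-free, each of its non-trivial normal subgroups contains $\Lambda_0$. Hence $F$, which is a vertex stabilizer for the other tree, is commensurated and core-free in $\Lambda$. We fix a basis element $x$ of $F$.

The first lemma converts core-freeness into independence.

**1.4 Lemma.** *Let a finitely generated group $L$ act on a set $\Omega$. Let $A\le L$ be commensurated and core-free, and suppose that $A$ acts freely with finitely many orbits. Then there is a finite set $\mathcal F$ of functions $\Omega\to\mathrm{Alt}(5)$, each invariant under a subgroup of finite index in $A$, with the following property. The group generated by the $L$-translates of $\mathcal F$ maps onto $\mathrm{Alt}(5)^I$ for every finite $I\subset\Omega$.*

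**Proof.** Let $\Sigma$ be a finite symmetric generating set for $L$, and let $A_0=A\cap\bigcap_{c\in\Sigma}c^{-1}Ac$. Take $\mathcal F$ to be the set of all $A_0$-invariant functions.

Suppose that $gy$ and $gy'$ lie in the same $A_0$-orbit for every $g\in L$, say $gy'=a_g\,gy$. For $c\in\Sigma$, the element $ca_gc^{-1}$ lies in $A$ and takes $cgy$ to $cgy'$. By freeness it equals $a_{cg}$. Thus every conjugate of $a_1$ lies in $A$, so $a_1=1$ and $y=y'$.

It follows that for $y\ne y'$ there are translates of elements of $\mathcal F$ that are trivial at $y'$ and take any given value at $y$. Since $\mathrm{Alt}(5)$ is perfect, products of iterated commutators of these give functions that are trivial on $I\smallsetminus\{y\}$ and take any given value at $y$. $\square$

The second lemma is a standard device in the study of groups acting on graphs (cf. [8]). Let $H$ act on a simplicial graph, which need not be locally finite. We write $H_z$ for the stabilizer of a vertex $z$, and $H^{[z]}$ for the subgroup fixing $z$ and all its neighbours.

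**1.5 Lemma.** *If $z_0,\dots,z_k$ is a path with $k\geq1$, then $H^{[z_0]}\cap\dots\cap H^{[z_{k-1}]}$ is subnormal in $H_{z_{k-1}}\cap H_{z_k}$.*

**Proof.** Put $D_j=H^{[z_j]}\cap\dots\cap H^{[z_{k-1}]}$. Then $D_{k-1}$ is normal in $H_{z_{k-1}}\cap H_{z_k}$. For $j\ge1$ the group $D_j$ fixes $z_{j-1}$, so it normalizes $H^{[z_{j-1}]}$. Hence $D_{j-1}$ is normal in $D_j$. $\square$

We shall use this together with the fact that, for $n\ge5$, a non-trivial subnormal subgroup of $\mathrm{Alt}(n)$ or $\mathrm{Sym}(n)$ contains $\mathrm{Alt}(n)$.

## 2 The proof of Theorem A

Let $Y,X,A,L,\mathcal V$ be as in (1.1), and let $V\subset Y$ be the finite set $A\backslash\mathcal V$.

Call two elements of $L$ *neighbours* if they agree at some point of $\mathcal V$. We choose a finite set $\mathcal C\subset L$ such that

- $\mathcal C$ contains $1$ and a generating set for $A$;
- $\mathcal C$ contains a generating set for $L$, each member of which fixes a point of $\mathcal V$;
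- any two elements of $\mathcal C$ are joined by a chain of neighbours in $\mathcal C$.

To achieve the last condition, write each generator of $A$ as a product $c_1\cdots c_m$ of elements fixing points of $\mathcal V$, and include all the partial products $c_1\cdots c_j$.

**2.1 The Construction.** We shall attach to each point of $V$ a rose whose petals have length 1 and are labelled by a finite alphabet, and then build a correspondence on the resulting space. Throughout this section an *edge* of such a space, or of one of its coverings, is a lift of a petal.

The points of a correspondence that lie over $V$ will be called *states*. The *type* of a state $u$ is the pair $(p(u),p(\bar u))$. A covering is specified by its restriction to $Y$ together with an action of each letter on the states, preserving the fibres of $p$.

*Step 0.* The initial alphabet consists of the basis of $F$ and five further letters, called *lamps*. Let $Z_0$ be the resulting space.

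Let $\widehat Z$ be the subspace $(X\times F)\cup(\mathcal V\times T_F)$ of $X\times T_F$, with five loops attached at each point of $\mathcal V\times F$, in its length metric. This is a regular covering of $Z_0$ with deck group $A\times F$. The group $L\times\Lambda$ acts on $\widehat Z$. So does each function $\mathcal V\times F\to\mathrm{Alt}(5)$, by permuting the loops at each point.

Let $\mathcal F$ be given by Lemma 1.4 for the action of $L\times\Lambda$ on $\mathcal V\times F$ and the subgroup $A\times F$. Each element of $\mathcal F$ commensurates the deck group.

*Step 1.* We take the following correspondences on $Z_0$:

- the correspondence of $(c,1)$ for each $c\in\mathcal C$, whose restriction to $Y$ is $Y_c^+\sqcup Y_c^-$;
- the correspondence of each $f\in\mathcal F$;
- the union of $Y\times E_\Lambda^{(0)}$ and $V\times E_\Lambda$, with five lamp loops at each state, where $\iota$ acts on the second coordinate and preserves lamp labels.

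Let $\Gamma_1$ be the fundamental group of the mapping torus of their union. It acts on $\widetilde Z_0$ as the group of all lifts of the elements of $\langle L\times\Lambda,\mathcal F\rangle$. The mapping torus contains a copy of the complex of (1.3) at each point of $V$.

*Step 2.* The next correspondence will kill $A$ in finite quotients. Choose $n\ge5$ with $n!/2>[\Lambda:\Lambda_0]$, and take $n$ copies of $Y_c^+\sqcup Y_c^-$ for each $c\in\mathcal C$. Call the states in these copies of the $Y_c^+$ *positive*.

Each type that occurs among the positive states occurs at least $n$ times. Let $F$ act on the positive states of each type through a surjection onto their alternating group. Transport this action by $\iota$ to the remaining states, and let the lamps act trivially. Then $\iota$ extends over the edges so as to preserve labels.

By the choice of $n$, the normal subgroup $F\cap\Lambda_0$ is transitive on the positive states of each type. So is the subgroup of words of even length in $F$.

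*Step 3.* We now enlarge the local actions. Take two copies of the union of the correspondences in Steps 1 and 2, and call their states *old*. The lamps fix every old state. Each type that occurs, including every type $(v,v)$, is the type of at least three old states.

Add four *blocks*, numbered $1$ to $4$. Each is a copy of $Y\times\{0,1\}\times\{+,-\}$, on which $\iota$ reverses the sign. Let $\delta$ be the permutation of the states that changes the middle coordinate in each block and fixes the old states. It commutes with $\iota$. Every letter of the initial alphabet is to act on the blocks by $\delta$.

Consider the 3-cycles $\zeta$ that permute three states of the same type, at least two of which are old. For each of them introduce a *new letter* $e_\zeta$, acting on the states by $\zeta$ followed by $\delta$. Let $\mathcal A$ be the enlarged alphabet, $Z\supset Z_0$ the corresponding space, and $E\to Z$ the covering just described.

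Put $\theta(e_\zeta^{\pm1})=e_{\iota\zeta\iota}^{\pm1}$. The involution $\theta$ fixes no new letter, because $\iota$ preserves no set of three states. Say that $e_\zeta^{\pm1}$ *meets* a block if $\zeta$ moves a state of that block. Each letter meets at most one block.

It remains to define $\iota$ on the edges that we have added. In block $k$, the edges whose labels do not meet the block form families of parallel edges joining $(v,0,\pm)$ to $(v,1,\pm)$. We are free to match the $+$ family with the $-$ family by any bijection. Every other added edge has a new label, and we send the $e_\zeta$-edge leaving $u$ to the $\theta(e_\zeta)$-edge leaving $\bar u$. This is consistent at the terminal vertices, and $\iota$ remains a free involution.

Thus in block $k$, the edge that leaves $(v,0,+)$ with label $\alpha\in\mathcal A^{\pm1}$ is sent to the edge that leaves $(v,0,-)$ with label $\tau_k(\alpha)$. Here $\tau_k$ may be any permutation that agrees with $\theta$ on the labels meeting block $k$.

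Let $\mathcal A_{12}\subset\mathcal A^{\pm1}$ be the set of labels that meet neither block 1 nor block 2. Choose $\tau_1,\tau_2$ to agree with $\theta$ outside $\mathcal A_{12}$ and to restrict to generators of $\mathrm{Alt}(\mathcal A_{12})$. Define $\mathcal A_{34}$ and choose $\tau_3,\tau_4$ in the same way.

This completes the construction. Let $W$ be the mapping torus and let $\Gamma=\pi_1W$, which acts freely and cocompactly on $\widetilde Z\times T$.

Let $\mathcal W\subset\widetilde Z$ be the preimage of $V$. We call its elements *vertices*, and we call the copies of $X$ in $\widetilde Z$ *pieces*. Each vertex lies in exactly one piece. We identify one piece with $X$, so that $X\subset\widetilde Z_0\subset\widetilde Z$.

Let $H$ be the closure of the image of $\Gamma$ in $\mathrm{Sym}(\mathcal W)$, in the topology of pointwise convergence. Balls in $\mathcal W$ are finite, so $H$ is totally disconnected and locally compact, with compact open vertex stabilizers. It is transitive on $\mathcal W$, because $L$ is transitive on $\mathcal V$.

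**2.2 Lemma.** (1) *For each $z\in\mathcal W$, the group $H_z$ induces at least the alternating group on the edges at $z$.*

(2) *The monodromy group of $E\to Z$ is $\mathrm{Alt}(d)$, where $d$ is the degree.*

**Proof.** (1) For $u=(v,0,+)$ in block $k$, the segment $t_u$ is a loop. It gives an element of $\Gamma$ that fixes a vertex over $v$ and permutes the edges there by $\tau_k^{\pm1}$. The commutator subgroup of $\langle\tau_1,\tau_2\rangle$ is $\mathrm{Alt}(\mathcal A_{12})$, and that of $\langle\tau_3,\tau_4\rangle$ is $\mathrm{Alt}(\mathcal A_{34})$. The two sets overlap and cover $\mathcal A^{\pm1}$, so these groups generate $\mathrm{Alt}(\mathcal A^{\pm1})$.

(2) If every new letter acted by $\delta$ alone, then $E$ would be a union of two isomorphic coverings and its monodromy would be even. Inserting 3-cycles does not change parity, so the monodromy lies in $\mathrm{Alt}(d)$.

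For states $u,u'$ over $v$, write $u\sim u'$ if they are equal or are both moved by some 3-cycle in the monodromy group at $v$. Two overlapping 3-cycles generate the alternating group on the union of their supports. So $\sim$ is an equivalence relation, and it suffices to show that each fibre is a single class.

The relation is preserved by transport along paths. If $\ell$ is a lamp, then the word $e_\zeta\ell^{-1}$ acts by $\zeta$. Hence $u\sim u'$ whenever $u$ and $u'$ have the same type and one of them is old.

Fix one copy of $Y_1^+=Y$ in $E$. Call a state *good* if it is equivalent to the state of this copy in the same fibre. If one state in a component of $p^{-1}(Y)$ is good, then all are.

States of type $(v,v)$ are good, which accounts for all components other than the copies of the $Y_c^\pm$. If $cy=c'y$ with $y\in\mathcal V$, then the images of $y$ in $Y_c^+$ and $Y_{c'}^+$ have the same type, as do their images under $\iota$. Following chains of neighbours from $1$, we see that every state is good. $\square$

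We make $\mathcal W$ into a graph $\mathcal G$ by joining two vertices if they lie in the same piece or are the ends of an edge. A geodesic in $\mathcal G$ does not backtrack and does not take two consecutive steps within a piece. The next lemma is the heart of the proof.

**2.3 Lemma.** *Let $z_0,\dots,z_k$ be a geodesic in $\mathcal G$, with $k\ge1$. Then $D=H^{[z_0]}\cap\dots\cap H^{[z_{k-1}]}$ induces at least the alternating group on the edges at $z_k$ that do not lead to $z_{k-1}$.*

**Proof.** We use induction on $k$. Call a geodesic *standard* if it starts in $X$ and every edge that it crosses is read as $x$, in the positive direction.

We first move the given geodesic to a standard one by an element of $H$. Suppose that $z_0,\dots,z_j$ is standard, that $j<k$, and that the next step crosses an edge. The $x$-edge leaving $z_j$ does not lead back to $z_{j-1}$. By the inductive hypothesis, or by 2.2(1) if $j=0$, we can move the next step onto this edge while fixing $z_0,\dots,z_j$.

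So assume that the geodesic is standard. It lies in $\widetilde Z_0$, and its vertices have distinct images in $\mathcal V\times F\subset\widehat Z$. Indeed, each edge multiplies the second coordinate by $x$, and a step within a piece changes the first coordinate.

By Lemma 1.4, the group $\langle L\times\Lambda,\mathcal F\rangle$ contains a function that is trivial at the images of $z_0,\dots,z_{k-1}$ and has order 3 at the image of $z_k$. Let $g\in\Gamma_1$ act on $\widetilde Z_0$ as the lift of this function that fixes $z_0$. Then $g$ fixes the geodesic, and fixes pointwise every piece that the geodesic meets. For $i<k$ it fixes every edge of $\widetilde Z_0$ at $z_i$.

Now regard $g$ as an element of $\Gamma$. At an old state, $\iota$ changes new labels by $\theta$. Hence at the vertices of $\widetilde Z_0$ each element of $\Gamma_1$ changes new labels by $\theta$ or not at all. It follows that $g^2\in D$, and $g^2$ acts non-trivially on the edges at $z_k$.

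By Lemma 1.5, it now suffices to show that $H_{z_{k-1}}\cap H_{z_k}$ induces at least the alternating group on the edges in question. If the last step crosses an edge, this follows from 2.2(1). Otherwise this group contains the subgroup fixing all vertices of the piece through $z_k$. That subgroup is normal in $H_{z_k}$ and contains $g^2$, so 2.2(1) again gives the result. $\square$

We need notation for some elements of $\Gamma$ arising from one of the two copies of Step 2. Fix a basepoint $y_0\in\mathcal V$, and let $[y,y']$ denote the image in $Y$ of the geodesic in $X$ from $y$ to $y'$. Given one of the $n$ copies of $Y_c^+$, and a point $y\in\mathcal V$ with image $u$ in that copy, put
$$\hat c=[y_0,cy]\cdot t_u^{-1}\cdot[y,y_0]\ \in\Gamma .$$
The cylinder $Y_c^+\times[0,r]$ shows that $\hat c$ does not depend on $y$. It preserves the piece $X$ and acts on it by $c$.

**2.4 Lemma.** *A non-trivial normal subgroup $N$ of $H$ has non-trivial vertex stabilizers and at most two orbits on $\mathcal W$.*

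**Proof.** Choose $m\in N$ and $z\in\mathcal W$ with $mz\ne z$. Lemma 2.3 provides $h\in H^{[z]}$ that fixes $mz$ and acts non-trivially on the edges there. Then $m^{-1}hmh^{-1}\in N$ fixes $z$ and acts non-trivially on the edges at $z$.

By normality, 2.2(1) and the transitivity of $H$, every $N_z$ is transitive on the edges at $z$. So the two ends of any edge-path of even length lie in the same $N$-orbit.

Next, let $c\in\mathcal C$ fix $y\in\mathcal V$. The image $u$ of $y$ in a copy of $Y_c^+$ is a positive state of type $(v,v)$. Choose $w\in F$ of even length that carries $u$ to a state in a copy of $Y_1^+$.

The involution of Step 2 preserves labels, so $\hat c$ fixes the path labelled $w$ that starts at $y$. On $Y_1^+$ the involution covers the identity of $Y$. Hence $\hat c$ fixes pointwise the piece through the other end $y'$ of this path.

Take $m\in N$ with $my'=y$. Then $\hat c\,m\hat c^{-1}m^{-1}\in N$ acts on $X$ by $c$. These elements $c$ generate $L$, so the vertices of $X$ lie in one $N$-orbit. By normality the same holds for every piece.

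We conclude that two vertices lie in the same $N$-orbit whenever they are joined by a path in $\mathcal G$ that crosses an even number of edges. $\square$

Let $\Gamma_0$ be the intersection of the subgroups of finite index in $\Gamma$.

**2.5 Lemma.** *$\Gamma_0$ is non-trivial and contains $A$.*

**Proof.** Let $N$ be normal of finite index in $\Gamma$. For paths $\gamma,\gamma'$ in $W$ with the same endpoints, write $\gamma\equiv\gamma'$ if the loop $\gamma^{-1}\gamma'$ represents a conjugacy class in $N$.

The group $\Lambda_0$ has no non-trivial finite quotients, and $W$ contains the complex of (1.3) at each $v\in V$. So every $w\in F\cap\Lambda_0$, read as a loop at any $v$, satisfies $w\equiv1$. In particular $\Gamma_0\ne1$.

Let $u,u'$ be positive states of the same type, and choose $w\in F\cap\Lambda_0$ carrying $u$ to $u'$. The strip over this path shows that $t_uw$ is homotopic to $wt_{u'}$. Hence $t_u\equiv t_{u'}$.

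It follows that the class of $\hat c$ modulo $N$ does not depend on the copy of $Y_c^+$, and that $\hat c\equiv\hat c'$ if $c$ and $c'$ are neighbours. Therefore $\hat c\equiv\hat1$ for all $c\in\mathcal C$.

On the other hand, if $a\in A\cap\mathcal C$, then the images of $y_0$ in $Y_a^+$ and $Y_1^+$ have the same type. Taking $y=y_0$ in the definition gives $\hat a\equiv a\hat1$. Thus $a\in N$. $\square$

**2.6 The Proof of Theorem A.** We use two known results.

*Burger–Mozes* [8, Propositions 3.2.1 and 3.3.1]. Let $d\ge6$. If a non-discrete, vertex-transitive group of automorphisms of the $d$-regular tree has local action $\mathrm{Alt}(d)$, then its closure is the universal group $U=U(\mathrm{Alt}(d))$. This has a simple open subgroup $U^+$ of index 2. As $U^+$ has trivial centralizer, it is contained in every non-trivial subgroup of $U$ that it normalizes.

*Bader–Shalom* [3, Theorem 1.1]. Let $H_1,H_2$ be non-discrete, compactly generated, totally disconnected, locally compact groups in which every non-trivial closed normal subgroup is cocompact. If a cocompact lattice in $H_1\times H_2$ projects densely to each factor, then its non-trivial normal subgroups have finite index.

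The kernel of the action of $\Gamma$ on $T$ lies in $\pi_1Z$, so it acts freely on $\mathcal W$. It therefore embeds as a closed subgroup of $H$, which is normal because $\Gamma$ is dense. By Lemma 2.4 it is trivial.

Thus the infinite group $\pi_1Z$ acts faithfully on $T$ while fixing a vertex, and $\Gamma$ is not discrete in $\mathrm{Aut}(T)$. By 2.2(2), its closure is $U$.

Similarly, the kernel of $\Gamma\to H$ acts freely on the vertices of $T$. It is a discrete normal subgroup of $U$, and hence is trivial. The stabilizers in $\Gamma$ of points of $\mathcal W$ are infinite, so $H$ is not discrete.

The action of $\Gamma$ on $\mathcal W\times T^{(0)}$ is free and has finitely many orbits. So $\Gamma$ is a cocompact lattice in $H\times U$, with dense projections, and both factors are compactly generated. By Lemma 2.4, the non-trivial closed normal subgroups of $H$ are cocompact.

It follows from the Bader–Shalom theorem that every non-trivial normal subgroup of $\Gamma$ has finite index. In particular $\Gamma_0$ has finite index.

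To see that $\Gamma_0$ is simple, let $N$ be a non-trivial normal subgroup of it. The closure of $\Gamma_0$ in $U$ contains $U^+$. Hence so does the closure of each of the finitely many $\Gamma$-conjugates of $N$. Since $U^+$ is perfect, the iterated commutator of these conjugates is non-trivial, and so is their intersection. This intersection is normal in $\Gamma$, so $N$ has finite index, and $N=\Gamma_0$.

Let $\overline Y\to W$ be the finite covering corresponding to $\Gamma_0$. By Lemma 2.5 the isometric embedding $Y\to W$ lifts to $\overline Y$. The lift preserves lengths of paths and the covering map does not increase distances, so the lift is an isometric embedding. $\square$

**2.7 Remark.** If $Y$ is a polyhedral complex of dimension $n\ge1$ on whose universal cover $L$ acts cellularly, then $\overline Y$ is a polyhedral complex of dimension $n+1$. If $Y$ is cubically flexible, then $\overline Y$ is a cube complex containing $Y$ as a subcomplex.

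## 3 The proof of Theorem B

We first produce commensurations of right-angled Artin groups. Let $F^+$ be the free product of $F$ and the free group on five lamps. Let $\Theta$ be a finite simplicial graph, whose vertices we call *colours*. Let $P$ be the graph product over $\Theta$ of copies $F_v^+$ of $F^+$.

This is a right-angled Artin group. Let $S$ be its Salvetti complex, and identify the vertex set of $\widetilde S$ with $P$. We write $F_v$ and $x_v$ for the copies of $F$ and $x$ in $F^+_v$. We write $P_{\mathrm{lk}(v)}$ for the subgroup generated by the $F_w^+$ with $w$ adjacent to $v$.

**3.1 Proposition.** *There is a finitely generated group $L_0\supset P$ of colour-preserving automorphisms of $\widetilde S$ in which $P$ is commensurated and core-free. Its vertex stabilizers induce all colour-preserving permutations of the edges at a vertex.*

**Proof.** Let $L_0$ be generated by $P$ and by lifts of three finite families of automorphisms of regular coverings of $S$. Each of these automorphisms commensurates the deck group, so its lifts commensurate $P$.

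(a) The covering with deck group $\prod_vF_v^+$ is the subcomplex of a product of trees formed by the cubes whose colours are pairwise adjacent. The automorphisms of each tree act on it. The quotient of the tree for $F^+_v$ by the words of even length has two vertices, and its edges may be permuted arbitrarily. We take a lift of each such permutation. This secures the assertion about vertex stabilizers.

(b) Let $\widehat S$ be the covering with deck group $\prod_vF_v$, obtained by killing the lamps as well. In the preceding description each tree is now replaced by $T_F$ with five loops at every vertex. We take generators for the action of $\prod_v\Lambda$ on $\widehat S$.

(c) For each $v$, let $\Omega_v$ be the product of the $F_w$ with $w$ not adjacent to $v$, including $w=v$. A function $\Omega_v\to\mathrm{Alt}(5)$ acts on $\widehat S$ by permuting the lamp loops of colour $v$. This respects the cubes, because the function is constant in the directions adjacent to $v$. We take the functions given by Lemma 1.4 for the action of $\prod_w\Lambda$ on $\Omega_v$.

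Call a vertex of $\widetilde S$ *positive* if it is a positive word in the letters $x_v$. We claim that the stabilizer of $1$ in $L_0$ can move any vertex to a positive one.

By induction on length, it suffices to treat a vertex $ze$, where $z$ is positive, $e$ is a letter of colour $v$ or its inverse, and $|ze|=|z|+1$. Write $z=qs$, where $q$ and $s$ are positive, $s\in P_{\mathrm{lk}(v)}$, and $q$ is as short as possible. Let $1=z_0,\dots,z_j=q$ be the path given by a positive word for $q$. If $j\ge1$, its last colour is not adjacent to $v$. So the image of $q$ in $\Omega_v$ differs from the images of $z_0,\dots,z_{j-1}$.

Let $D\le L_0$ be the subgroup fixing $qP_{\mathrm{lk}(v)}$ pointwise and fixing all edges at $z_0,\dots,z_{j-1}$. Let $J$ be the stabilizer of $q$ and $z_{j-1}$, or of $q$ alone if $j=0$. The pointwise stabilizer of $qP_{\mathrm{lk}(v)}$ is normal in the stabilizer of $q$. So by Lemma 1.5, $D$ is subnormal in $J$.

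By (a), $J$ induces the symmetric group on the edges of colour $v$ at $q$ that do not lead to $z_{j-1}$. By (b), (c) and Lemma 1.4, $L_0$ contains the lift fixing $1$ of a function that is trivial at the images of $z_0,\dots,z_{j-1}$ and non-trivial at that of $q$. This lift lies in $D$. Hence $D$ is transitive on the edges just mentioned.

Among these are the edges labelled $e$ and $x_v$. An element of $D$ taking the first to the second fixes $z$, and does the same to the parallel edges at $z$. It therefore takes $ze$ to $zx_v$, proving the claim.

Now let $R\le P$ be normal in $L_0$. Its image in $\prod_vF_v$ is normalized by $\prod_v\Lambda$, and so is trivial. If $R$ contained an element $g\ne1$, then by the claim some conjugate $hgh^{-1}\in R$ would be a non-empty positive word. Such a word has non-trivial image in $\prod_vF_v$. So $R=1$. $\square$

**3.2 Proposition.** *Every compact, connected, virtually special cube complex $Y$ embeds isometrically, after subdivision, as a subcomplex of a cubically flexible complex.*

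**Proof.** We may assume that $\pi_1Y\neq1$. Take a finite regular special covering $Y'\to Y$ with deck group $Q$, and replace both complexes by their cubical subdivisions. Orient each edge towards the centre of the cube of higher dimension. This orientation is preserved by parallelism and by $Q$.

Specialness [14] implies that the subdivided complex $Y'$ has two properties:

- no vertex meets two edges dual to the same hyperplane;
- two edges at a vertex that are dual to crossing hyperplanes span a square.

Let $\mathcal H$ be the set of hyperplanes of $Y'$, regarded as the basis of $B=(\mathbb Z/3)^{\mathcal H}$. Let $\Theta$ be the graph on $B$ in which two vectors are adjacent if their difference is $v-w$ for some crossing hyperplanes $v,w$. The subgraph induced on $\mathcal H$ is the crossing graph of $Y'$.

The group $Q'=B\rtimes(Q\times\{\pm1\})$ acts transitively on the vertices of $\Theta$. It is generated by vertex stabilizers, because every translation is a product of two point reflections. Form $P$ and $S$ from $\Theta$. Then $Q'$ acts on $S$ by permuting colours.

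We use an equivariant form of the canonical completion of Haglund and Wise [14]. For $v\in\mathcal H$, let $r_v$ be the involution of the vertex set of $Y'$ that exchanges the ends of each edge dual to $v$ and fixes all other vertices. For $v\in B\smallsetminus\mathcal H$, put $r_v=1$.

The two properties above show that $r_v$ is well defined, and that $r_v$ and $r_w$ commute if $v$ and $w$ are adjacent. Letting every letter of colour $v$ act by $r_v$, we obtain a finite connected covering $C\to S$ with the same vertex set as $Y'$. The group $Q$ acts on $C$, covering its action on $S$.

Identify each oriented edge of $Y'$ dual to $v$ with the $x_v$-edge of $C$ that has the same initial vertex. This embeds $Y'$ equivariantly in $C$.

There is also an equivariant retraction $C\to Y'$. It sends an edge of colour $v$ at a vertex to the edge of $Y'$ at that vertex dual to $v$, if there is one, and collapses it otherwise. On each cube it is a coordinate projection.

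Since $Q$ acts freely on $Y'$, it acts freely on $C$. So $Y^+=Q\backslash C$ is a compact non-positively curved cube complex. It retracts onto $Y$ without increasing distances, so $Y$ is isometrically embedded in it.

Let $L$ be generated by $L_0$ and the lifts of $Q'$. It commensurates $P$, and $P$ is core-free in it. The deck group $A=\pi_1Y^+$ lies in $L$ and is commensurable with $P$. If $R\le A$ is normal in $L$, then for suitable $m$ the $m$-th powers of its elements generate a normal subgroup of $L$ inside $P$. As $A$ is torsion-free, this forces $R=1$.

Let $\mathcal V$ be the set of midpoints of edges of $\widetilde S$. It is a single $L$-orbit. Let $L'\le L$ be generated by the stabilizers of its points.

Every edge is inverted by an element of $L_0$, so $L'\cap L_0$ is transitive on vertices. An element of $L_0$ that fixes a vertex is a product of two elements that fix edges, since the edges of different colours can be permuted independently. Thus $L_0\le L'$.

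An element of $Q'$ that fixes a colour has a lift that fixes an edge. So $L'=L$. After one more subdivision, $\mathcal V$ consists of vertices and $Y^+$ is cubically flexible. $\square$

**3.3 The Proof of Theorem B.** Part (1) follows from Proposition 3.2, Theorem A and (2.7).

For part (2) we show that the quotient is itself flexible. Let $A$ be a torsion-free lattice in $\mathrm{PGL}_n(\mathbb Q_p)$; it is necessarily cocompact. We refer to [17] for the facts about arithmetic groups that follow.

By Margulis's arithmeticity theorem, there are a number field $K$, a place $\nu$ with $K_\nu=\mathbb Q_p$, and an adjoint $K$-form $\mathbf G$ of $\mathrm{PGL}_n$ such that $A$ is a $\{\nu\}$-arithmetic subgroup of $\mathbf G(K)$. Choose a finite set of finite places containing $\nu$ and a second place at which $\mathbf G$ is isotropic. Take it large enough that the corresponding arithmetic group $L$ contains $A$.

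Then $L$ is finitely generated and commensurates $A$, which has infinite index in it. By Margulis's normal subgroup theorem, $A$ is core-free.

By strong approximation, the closure of $L$ contains the image of $\mathrm{SL}_n(\mathbb Q_p)$. So the stabilizer in $L$ of a chamber is transitive on the other chambers in each of its panels. Every panel contains at least three chambers. Hence the chamber stabilizers generate a chamber-transitive subgroup, which must be $L$. We take $\mathcal V$ to be the set of barycentres of chambers, and apply Theorem A and (2.7). $\square$

## 4 Obstructions

A group that acts properly on a proper CAT(0) space with a rank one element is either virtually cyclic or acylindrically hyperbolic [20]. In neither case is it simple [13].

**4.1 The Proof of Theorem C.** Theorem A and (2.7) show that (2) implies (1). Condition (2) implies residual finiteness by (1.1), since local isometries are $\pi_1$-injective [7, II.4].

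Assume (1), and let $\Gamma$ be the simple group. Then $\widetilde Y$, suitably subdivided, is a convex subcomplex of a CAT(0) cube complex on which $\Gamma$ acts freely and cocompactly.

Pass to the essential core $X$ by collapsing the inessential hyperplanes [12]. The action remains proper and cocompact, and is free because $\Gamma$ is torsion-free. Every hyperplane meeting $\widetilde Y$ is essential, so $\widetilde Y$ remains a convex subcomplex.

By the rank rigidity theorem of Caprace and Sageev [12], either $\Gamma$ contains a rank one element or $X$ is a product of unbounded subcomplexes. Only the second is possible. As $\widetilde Y$ is irreducible, we may write $X=X_1\times X_2$ with $\widetilde Y\subset X_1\times\{o\}$ for some vertex $o$.

Being simple, $\Gamma$ preserves the factors and acts faithfully on each. The stabilizer $A$ of $o$ contains $\pi_1Y$ and acts freely and cocompactly on $X_1$. It is commensurated by $\Gamma$ because $X_2$ is locally finite, and it is core-free because it is a proper subgroup.

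The stabilizers of the vertices in any one $\Gamma$-orbit in $X_1$ generate a non-trivial normal subgroup, which is $\Gamma$. Thus $A\backslash X_1$ is cubically flexible, and $Y\to A\backslash X_1$ is the required map. $\square$

**4.2 Example.** The 1-point union of a circle with the complex of (1.3) satisfies the hypotheses of Theorem C, and its fundamental group is not residually finite. So Theorem B(1) becomes false if "virtually special" is replaced by "non-positively curved".

We turn to $G_{LM}$. Let $Z=\langle a,b\rangle\cong\mathbb Z^2$. The element $t$ commensurates $Z$ and acts on $Z\otimes\mathbb R$ as the rotation with eigenvalues $(3\pm4i)/5$. No non-zero power of these numbers is an algebraic integer. In particular, the rotation has infinite order.

**4.3 Proposition.** *Let $\Gamma$ be a cocompact lattice in a product $H_1\times H_2$ of totally disconnected locally compact groups. Suppose that both projections $p_i:\Gamma\to H_i$ are injective and that all abelian subgroups of $\Gamma$ are finitely generated. Then $\Gamma$ does not contain $G_{LM}$.*

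**Proof.** Suppose that it does. We use Willis's theorem on commuting automorphisms [22], applied to $p_i(Z)$. It provides a compact open subgroup $K_i\le H_i$, finitely many homomorphisms $\rho_j:Z\to\mathbb Z$ and constants $c_j>0$ such that the scale function of $H_i$ satisfies
$$\log s(p_i(z))=\sum_jc_j\max\{\rho_j(z),0\}\qquad(z\in Z).$$
Moreover, $p_i(Z)$ normalizes $K_i$ if this expression vanishes identically.

The scale is invariant under conjugation. So the piecewise linear function on the right, extended to $Z\otimes\mathbb R$, is invariant under a rotation of infinite order. It must therefore vanish, and $p_i(Z)$ normalizes $K_i$.

The subgroup $Z_i=Z\cap p_i^{-1}(K_i)$ is commensurated by $t$, so it has rank 0 or 2. Since $\Gamma$ is discrete, $Z_1\cap Z_2$ is trivial. We may therefore assume that $Z_1$ is trivial.

Then $J=K_1\,p_1(Z)$ is open in $H_1$, and $J/K_1\cong\mathbb Z^2$. Its commensurator $O$ in $H_1$ is an open subgroup containing $p_1(t)$. As $K_1$ is the set of elements of $J$ that lie in compact subgroups, conjugation defines a homomorphism $\rho:O\to\mathrm{GL}_2(\mathbb Q)$. It is trivial on $J$.

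Let $A=p_1(\Gamma\cap(H_1\times K_2))$. This is a cocompact lattice in $H_1$. It is isomorphic to a subgroup of the profinite group $K_2$, so it is residually finite.

Since $O$ and $J$ are open, $A$ meets each of them in a cocompact lattice. Hence $\rho(A\cap O)$ has finite index in $\rho(O)$, and there is $g\in A\cap O$ with $\rho(g)=\rho(p_1(t))^k$ for some $k>0$. Also $A\cap J$ has a subgroup $Z'\cong\mathbb Z^2$ of finite index, which $g$ commensurates.

In the finitely generated, residually finite group $\Delta=\langle Z',g\rangle$, the profinite closure of $Z'$ is abelian, commensurated and separable. Caprace, Kropholler, Reid and Wilson [10] proved that a separable commensurated subgroup of a finitely generated group has a subgroup of finite index that is normal in the whole group. So $\Delta$ has an abelian normal subgroup $Z''$ containing a subgroup of finite index in $Z'$.

By hypothesis $Z''$ is finitely generated, so the eigenvalues of $g$ on $Z''\otimes\mathbb Q$ are algebraic integers. But they include $((3\pm4i)/5)^k$, a contradiction. $\square$

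**4.4 The Proof of Theorem D.** We may assume that $\Gamma$ is infinite. By the structure theory of Caprace and Monod [11], $X$ splits canonically as the product of a Euclidean space, irreducible symmetric spaces, and irreducible spaces whose isometry groups are totally disconnected.

Being simple, $\Gamma$ preserves this splitting and acts faithfully on each factor. Finitely generated linear groups are residually finite, so there are no Euclidean or symmetric factors.

If there are at least two factors, then $\Gamma$ is a cocompact lattice, with injective projections, in a product of two totally disconnected groups. Its abelian subgroups are finitely generated [7, II.7], so Proposition 4.3 applies.

Finally, suppose that $X$ is a Euclidean building and that $G_{LM}\le\Gamma$. By the Flat Torus Theorem [7, II.7], $Z$ preserves a flat plane, which $t$ takes to a parallel plane. So $t$ acts on the boundary circle of this plane as a rotation of infinite order. Some power of $t$ preserves the types of points in the thick spherical building at infinity. But the circle lies in an apartment, where each type occurs only finitely often. This is a contradiction. $\square$
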